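\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{The maximal number of zeros of rational harmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ and $r$ be rational functions of degrees $n>m\ge1$. We prove that $R(z)-\overline{r(z)}$ has at most $2mn+3(n-m)-2$ zeros, and that this number is attained for all $n$ and $m$. The case $m=1$ is the $5n-5$ theorem of Khavinson and Neumann. For $m>1$ the result lowers a recent bound of Lundberg, Rosen and Zhang by $2(n-1)(m-1)$. For harmonic polynomials we obtain the bound $(m+2)n-m-\gcd(n,m)$, which is attained whenever $m$ divides $n$. This proves a conjecture of Lee, Lerario and Lundberg in a stronger form.
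\end{abstract}
\maketitle

\section{Introduction}

D. Khavinson and G. Neumann~\cite{kn} used complex dynamics to prove that $R(z)=\overline z$ has at most $5n-5$ solutions when $R$ is a rational function of degree $n>1$. Gravitational lenses found by S. H. Rhie~\cite{rhie} attain this bound. At the end of~\cite{kn}, the authors asked when $R(z)-\overline{r(z)}$, with both $R$ and $r$ rational, has finitely many zeros, and how many it can have.

Let $n=\deg R>\deg r=m\ge1$. Clearing denominators gives a polynomial in $z$ and $\overline z$ of bidegree $(n,m)$, and elimination gives the bound $n^2+m^2$ (see~\cite{klp}). Recently E. Lundberg, Z. Rosen and T. Zhang~\cite{lrz} proved that any polynomial of this bidegree with finitely many zeros has at most
\begin{equation}\label{eq:lrz}
(4m+1)n-5m
\end{equation}
of them, and that in this generality the coefficient $4m+1$ is optimal. In this note we find the exact answer to the question in~\cite{kn}.

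\begin{theorem}\label{thm:main}
Let $R$ and $r$ be rational functions of degrees $n>m\ge1$. Then
\[
\#\{z\in\C_\infty: R(z)=\overline{r(z)}\}\le 2mn+3(n-m)-2 .
\]
For all $n>m\ge1$ there are $R$ and $r$ of these degrees for which $R-\overline r$ has this many zeros in $\C$, all of them non-singular.
\end{theorem}

For $m=1,2,3$ the maximum is thus $5n-5$, $7n-8$, $9n-11$. It is smaller than \eqref{eq:lrz} by $2(n-1)(m-1)$, and smaller than $n^2+m^2$ by $(n-m-1)(n-m-2)$. The inequality is the case $g=0$ of the next result.

\begin{theorem}\label{thm:genus}
Let $R$ and $r$ be meromorphic functions of degrees $n>m\ge1$ on a compact connected Riemann surface $S$ of genus $g$. Then
\[
\#\{z\in S: R(z)=\overline{r(z)}\}\le 2mn+3(n-m)+2g-2 .
\]
\end{theorem}

One may take for $S$ the normalization of an irreducible curve $P(z,w)=0$ of bidegree $(n,m)$, with $R=w$ and $r=z$. Theorem~\ref{thm:genus} then gives \eqref{eq:lrz} if the curve is smooth in $\C_\infty^2$, where $g=(n-1)(m-1)$, and a smaller bound otherwise.

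We turn to harmonic polynomials. Let $W(n,m)$ be the maximal number of zeros in $\C$ of $p-\overline q$, where $p$ and $q$ are polynomials of degrees $n>m\ge1$. A. Wilmshurst~\cite{wil} showed that $W(n,n-1)=n^2$. The equality $W(n,1)=3n-2$ is due to Khavinson and G. \'Swi\c{a}tek~\cite{ks} and to L. Geyer~\cite{geyer}. S.-Y. Lee, A. Lerario and Lundberg~\cite{lll} disproved Wilmshurst's conjectured formula for $W$, and conjectured that $W(n,m)\le 2m(n-1)+n$. This is left open in~\cite{lrz}. Known lower bounds include $m^2+m+n$~\cite{kls} and $n\sqrt m$~\cite{lun}.

\begin{theorem}\label{thm:poly}
For all $n>m\ge1$,
\[
(m+2)n-4m<W(n,m)\le (m+2)n-m-\gcd(n,m).
\]
The upper bound is attained if $m$ divides $n$, and also if $n-m$ divides $2n$.
\end{theorem}

The upper bound is below the one conjectured in~\cite{lll} by at least $(n-1)(m-1)$, and its coefficient $m+2$ is optimal for every $m$.

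Our upper bounds build on the method of~\cite{lrz}. The map to $\CP^2$ in Section~\ref{sec:double}, the count of its positive double points, and the use of the Thom conjecture all come from that paper. There the method is applied to a smooth curve of genus $(n-1)(m-1)$. We apply it to the singular curve \emph{parametrized} by $(R,r)$. Its singularities give negative double points, which can be removed without raising the genus. For polynomials we also change the surface near infinity. The examples in Sections~\ref{sec:sharp} and~\ref{sec:poly} supply the lower bounds, and their antecedents are noted there.

\section{Preliminaries}

We write $\C_\infty$ for the Riemann sphere and $h^*(z)=\overline{h(\overline z)}$. A zero of a smooth map of the plane is \textit{non-singular} if the Jacobian does not vanish there. It is then \textit{sense-preserving} or \textit{sense-reversing} according to the sign of the Jacobian, which for $R-\overline r$ equals $|R'|^2-|r'|^2$. Non-singular zeros persist, with their signs, under $C^1$-small perturbations. If $p,q$ are polynomials of degrees $n>m$ and all zeros of $p-\overline q$ are non-singular, the argument principle shows that their number is
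\begin{equation}\label{eq:arg}
N=n+2N_-,
\end{equation}
where $N_-$ counts the sense-reversing ones.

Let $\Phi$ be a smooth immersion of an oriented surface in $\CP^2$. A \textit{double point} is an unordered pair $s\ne t$ with $\Phi(s)=\Phi(t)$. We call $\Phi$ \textit{transverse} if the two sheets are transverse at each double point. Each double point then has an intersection sign. If the surface is closed, the \textit{degree} of $\Phi$ is its homology class as a multiple of the class of a line.

\begin{fact}\label{fact:thom}
If a transverse immersion of a closed connected oriented surface of genus $g$ in $\CP^2$ has degree $d\ge1$ and $\delta$ positive double points, then
\[
2g+2\delta\ge(d-1)(d-2),
\]
whatever the number of negative double points.
\end{fact}

For embeddings this is the Thom conjecture, proved in~\cite{km}; for spheres see~\cite{fs}. We recall how the general case follows from the theorem of~\cite{mst}: a smooth connected holomorphic curve of non-negative self-intersection in a compact K\"ahler surface has the least genus among smoothly embedded connected surfaces in its homology class. Perturb the immersion to remove triple points. Replace each positive double point by a handle. Near a negative double point the surface is modeled on two complex lines, one of them with reversed orientation. Blowing up the point separates the sheets, and their contributions to the exceptional class cancel. We get an embedded surface of genus $g+\delta$ in a blow-up of $\CP^2$, homologous to a smooth plane curve of degree $d$ that misses the blown-up points.

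The examples use two existence results. The first is from~\cite{geyer}.

\begin{fact}\label{fact:geyer}
For each $d\ge2$ there is a polynomial $E$ of degree $d$ such that $E(w)-\overline w$ has $3d-2$ zeros.
\end{fact}

\begin{fact}\label{fact:chain}
For each $k\ge2$ there is a polynomial $E$ of degree $k$ whose critical points $c_1,\dots,c_{k-1}$ are distinct and fixed by $G=\overline E$, with the following property. There are distinct fixed points $x_0,\dots,x_{k-1}$ of $G$ such that $x_{i-1}$ and $x_i$ lie on the boundary of the immediate basin $U_i$ of $c_i$.
\end{fact}

This is a special case of~\cite[Theorem 1.1]{llm}, by which every $2$-connected simple plane graph with $k+1$ vertices is dual to the Tischler graph of a critically fixed anti-rational map of degree $k$. The vertices of the Tischler graph are the critical points, and the valence of each exceeds its local degree by one. Each edge consists of two fixed internal rays and their common landing point. Take a $(k+1)$-gon triangulated by the diagonals from one vertex. The outer face gives a totally ramified fixed point, which we place at $\infty$, and the chain of triangles gives $c_1,\dots,c_{k-1}$.

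\section{Double points}\label{sec:double}

We treat two cases together. In the \textit{compact case}, $S,R,r$ are as in Theorem~\ref{thm:genus}. In the \textit{polynomial case}, $S=\C$ and $R,r$ are polynomials of degrees $n>m\ge1$. Let $F=(R,r):S\to\C_\infty^2$ and $C=F(S)$. We call the pair \textit{reduced} if $F$ is birational onto $C$. Then $F$ is an embedding outside the finite set $\Sigma\subset S$ lying over the singular points of $C$.

Put $\sigma(x,y)=(\overline y,\overline x)$ and
\[
Z=\{(s,t):F(s)=\sigma F(t)\}
 =\{(s,t):R(s)=\overline{r(t)},\ r(s)=\overline{R(t)}\}.
\]
This set is symmetric in $s$ and $t$, and its diagonal points are the solutions of $R=\overline r$. A reduced pair is \textit{regular} if, for each $(s,t)\in Z$, neither $s$ nor $t$ is in $\Sigma$ or is a pole of $R$ or $r$, and, in local coordinates,
\[
J(s,t)=R'(s)\overline{R'(t)}-r'(s)\overline{r'(t)}\ne0 .
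\]
The curves $C$ and $\sigma C$ then meet transversally at smooth points.

Let $\Pi(x,y)=[1:x+y:xy]$, extended holomorphically to a map $\C_\infty^2\to\CP^2$. It identifies $(x,y)$ with $(y,x)$ and with no other point, and it is locally biholomorphic off the diagonal. It maps each factor isomorphically onto a line. Hence, for maps $x,y$ from a closed surface to $\C_\infty$,
\begin{equation}\label{eq:deg}
\deg\Pi(x,y)=\deg x+\deg y .
\end{equation}

\begin{proposition}\label{prop:double}
Let $(R,r)$ be regular, and let $R-\overline r$ have $N$ zeros. A small homotopy supported near $\Sigma$ turns $\Phi=\Pi(R,\overline r)$ into a transverse immersion. The number of its positive double points is $(n^2+m^2-N)/2$ in the compact case and $(n^2-N)/2$ in the polynomial case.
\end{proposition}

\noindent\textit{Proof.}
In the compact case the two projections have degrees $n,m$ on $C$ and $m,n$ on $\sigma C$, so $\#Z=C\cdot\sigma C=n^2+m^2$. In the polynomial case $Z$ is given by two equations of degree $n$ in $(s,\overline t)$. Their leading forms are multiples of $s^n$ and $\overline t^{\,n}$, so there is no solution at infinity, and $\#Z=n^2$ by B\'ezout's theorem.

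No singular point of $C$ lies on $\sigma C$. We can therefore surround these points by small balls whose union $V$ misses $\sigma C\cup\sigma V$. Inside $V$ we make the usual perturbation to nodes. That is, we add a small generic affine function of the local parameter to each branch of $F$, and cut it off in an annulus on which $F$ is an embedding. Now $F$ is an immersion whose self-intersections are transverse, lie in $V$, and occur where $F$ is holomorphic. The set $Z$ has not changed. We keep the notation $F=(R,r)$ and $\Phi=\Pi(R,\overline r)$.

Where $R\ne\overline r$, the map $\Phi$ is an immersion because $F$ is. At a point $s$ where $R=\overline r$, the coordinate $R+\overline r$ of $\Phi$ has Jacobian $J(s,s)\neq0$. So $\Phi$ is an immersion everywhere. Its double points $\{s,t\}$ are of two kinds.

\begin{enumerate}
\item $F(s)=F(t)$. Here two holomorphic branches of $F$ meet transversally, hence positively, in $V$. On $V$ the map $(x,y)\mapsto\Pi(x,\overline y)$ is a local diffeomorphism that reverses orientation. So the double point is transverse and negative.

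\item $(s,t)\in Z$ and $s\ne t$. Then $R(s)\ne\overline{r(s)}$, since otherwise $F(s)=F(t)$ and $s\in\Sigma$. In the chart given by a local inverse of $\Pi$, the sheets are $(R,\overline r)$ near $s$ and $(\overline r,R)$ near $t$. The sum of their differentials is
\[
(\xi,\zeta)\longmapsto\Big(R'(s)\xi+\overline{r'(t)\zeta},\ \ \overline{r'(s)\xi}+R'(t)\zeta\Big).
\]
This map conjugates $\zeta$, applies a complex linear map of determinant $J(s,t)$, and then conjugates the second coordinate. Its real determinant is $|J(s,t)|^2>0$. So the double point is transverse and positive.
\end{enumerate}
There are $(\#Z-N)/2$ double points of the second kind. $\Box$

\section{Proof of Theorem \ref{thm:genus}}\label{sec:upper}

Suppose first that $(R,r)$ is regular. By \eqref{eq:deg}, the immersion of Proposition~\ref{prop:double} has degree $n-m$. Fact~\ref{fact:thom} gives
\[
2g+n^2+m^2-N\ge(n-m-1)(n-m-2),
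\]
which is the required inequality. Two lemmas reduce the general case to this one.

\begin{lemma}\label{lem:dense}
In either case of Section~\ref{sec:double}, let $(R,r)$ be a reduced pair with no common pole in $S$. Then $(R-c,r)$ is regular for almost every $c\in\C$.
\end{lemma}

\noindent\textit{Proof.}
The poles and the set $\Sigma$ do not depend on $c$. The equations of $Z$ become $R(s)-c=\overline{r(t)}$ and $R(t)-c=\overline{r(s)}$. If $s$ or $t$ is a pole, then one of them is a pole of $R$ and the other is a pole of $r$. One of the equations then has finite terms and determines $c$. This excludes finitely many $c$.

Let $S_0$ be $S$ with the poles removed, and let $S_0^*$ be $S_0$ with the conjugate complex structure. For the remaining $c$, the set $Z$ is the fiber over $(c,\overline c)$ of the algebraic map
\[
\Psi:S_0\times S_0^*\to\C^2,\qquad
\Psi(s,t)=\big(R(s)-\overline{r(t)},\ \overline{R(t)}-r(s)\big),
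\]
whose Jacobian is $J$. The critical values of $\Psi$, and the images of the finitely many curves on which $s\in\Sigma$ or $t\in\Sigma$, lie in the zero set of a non-zero polynomial $P$. Finally, $P(c,\overline c)\neq0$ for almost every $c$. $\Box$

\medskip
The idea of comparing two opposite perturbations also appears in~\cite{lrz}.

\begin{lemma}\label{lem:pm}
Let $z_1,\dots,z_N$ be distinct isolated zeros of a complex harmonic function $f$. For every small $c\ne0$, at least one of $f-c$ and $f+c$ has $N$ or more zeros.
\end{lemma}

\noindent\textit{Proof.}
Take disjoint small closed disks about the $z_j$, and let $c$ be so small that $|f|>|c|$ on their boundaries. The harmonic function $\im(f/c)$ vanishes at $z_j$. Unless it vanishes identically there, its zero set near the disk is a locally finite graph with no free ends and, by the maximum principle, no cycles. In either case the zero set contains two arcs from $z_j$ to the boundary that meet only at $z_j$. On each arc $f/c$ is real, starts at $0$, and ends with modulus greater than $1$, so it takes one of the values $\pm1$. Thus $f-c$ and $f+c$ have at least $2N$ zeros between them. $\Box$

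\medskip
Now let $(R,r)$ be arbitrary. The curves $C$ and $\sigma C$ are irreducible. They are distinct, since the degrees of their projections have ratios $n/m$ and $m/n$. The finite-to-one map $F$ sends the solutions of $R=\overline r$ into $C\cap\sigma C$, so the number $N$ of solutions is finite.

Choose $a\in\C$ that is not the value of $R$ at a solution, and replace $R,r$ by $1/(R-a)$ and $1/(r-\overline a)$. The solutions are unchanged, and there is now no common pole. If the pair is reduced, Lemma~\ref{lem:dense} gives arbitrarily small $c$ for which both pairs $(R\pm c,r)$ are regular. By Lemma~\ref{lem:pm}, one of them has at least $N$ solutions, and the bound follows.

In general $F$ factors through a map of some degree $\ell$ from $S$ onto the normalization of $C$. The latter has some genus $g_1$ and carries a reduced pair of degrees $n/\ell$ and $m/\ell$. Hence
\[
N\le 2mn/\ell+3(n-m)+\ell(2g_1-2),
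\]
and $\ell(2g_1-2)\le2g-2$ by the Riemann--Hurwitz formula. $\Box$

\section{Proof of Theorem \ref{thm:main}}\label{sec:sharp}

Only sharpness is left to prove. Put $d=n-m$. We will place $2mn$ zeros near a union of $m$ circles, and $3d-2$ more far away. Pencils of circles were used by S. Orevkov and F. Pakovich~\cite{op} to make two lemniscates meet maximally. For $m=1$ the construction is a variant of Rhie's device~\cite{rhie} of adding a small point mass.

\medskip\noindent\textit{The circles.}
The polynomials
\[
u=\tfrac12\big[(z+1)^m+(z-1)^m\big],\qquad
v=\tfrac12\big[(z+1)^m-(z-1)^m\big]
\]
are relatively prime, with leading terms $z^m$ and $mz^{m-1}$. In the variable $\zeta=(z-1)/(z+1)$ we have $u/v=(1+\zeta^m)/(1-\zeta^m)$. So $u/v$ has no critical points except possibly $z=\pm1$, and the set $|u/v|=1$ corresponds to the $m$ lines $\re\zeta^m=0$. None of these lines contains $\zeta=1$. In the $z$-plane they are therefore $m$ circles through $\pm1$, and each of them surrounds $0$.

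The zeros of $uv$ are simple. Together with $z=\infty$ they correspond to the roots of $\zeta^{2m}=1$, and each of our lines has $m$ of these roots on either side. So each circle surrounds exactly $m$ zeros of $uv$. It follows that the argument of
\[
h(z)=\frac{z^{n+m}}{u(z)v(z)}
\]
increases by $2\pi n$ around each circle. By Sard's theorem, for almost every $\theta$ the restriction of $\im(e^{i\theta}h)$ to each circle has at least $2n$ simple zeros other than $\pm1$. Call such $\theta$ \textit{admissible}. For admissible $\theta$, the real system
\begin{equation}\label{eq:limit}
|u/v|^2-1=0,\qquad \im(e^{i\theta}h)=0
\end{equation}
has at least $2mn$ non-singular solutions.

\medskip\noindent\textit{The functions.}
Choose a polynomial $E(w)=\kappa w^d+\cdots$ of degree $d$ such that $E(0)\ne0$, the angle $\theta=-\arg\kappa$ is admissible, and $E(w)-\overline w$ has $3d-2$ non-singular zeros. For $d=1$ take $E=\kappa(w-1)$ with $|\kappa|>1$. For $d\ge2$ start from Fact~\ref{fact:geyer}, obtain non-singular zeros from Lemma~\ref{lem:pm} and Sard's theorem, and then perturb the coefficients. Let
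\[
D(s)=s^dE(1/s)/\kappa .
\]
This is a polynomial of degree $d$ with $D(0)=1$. For $d=1$ it is $1-s$, whatever $\kappa$ is.

Write $z^{n+m}=Av+Bu$ with polynomials $A,B$ and $\deg A<m$. Then $B$ is monic of degree $n$, and $A/u+B/v=h$. For $\lambda>0$ define
\[
\eta=\frac{\lambda^{d-1}}{m\kappa},\qquad
r=\frac{u+\eta A}{v},\qquad
R=\frac vu+\frac{\eta B}{u\,D(\lambda z)} .
\]
Note that $\arg\eta=\theta$. The next paragraph needs $|\eta|+\lambda$ to be below a threshold that depends only on $n,m,\theta$ and $D$. For $d\ge2$ this holds once $\lambda$ is small. For $d=1$ we first fix $|\kappa|$ large and then take $\lambda$ small.

\medskip\noindent\textit{The degrees and the zeros near the circles.}
The polynomial $u+\eta A$ does not vanish at the zeros of $v$, so $\deg r=m$. The numerator $vD(\lambda z)+\eta B$ and the denominator $uD(\lambda z)$ of $R$ have degree $n$. At the zeros of $u$ the numerator is close to $v\ne0$. At the zeros of $D(\lambda z)$, which are large, it equals $\eta B\ne0$. So $\deg R=n$. In a fixed neighborhood of the circles, $r\ne0$ and
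\[
Rr=\Big(1+\frac{\eta A}{u}\Big)\Big(1+\frac{\eta B}{vD(\lambda z)}\Big)
=1+\eta\big(h+O(|\eta|+\lambda)\big),
\]
with a holomorphic error term. There $R=\overline r$ is equivalent to $Rr=|r|^2$, that is, to
\[
|r|^2-\re(Rr)=0,\qquad |\eta|^{-1}\im(Rr)=0 .
\]
This system is $C^1$-close to \eqref{eq:limit}. Hence $R-\overline r$ has at least $2mn$ non-singular zeros near the circles.

\medskip\noindent\textit{The distant zeros.}
Substitute $z=1/(\lambda w)$, so that $D(\lambda z)=w^{-d}E(w)/\kappa$. At infinity $r\sim z/m$ and $B/u\sim z^d$. As $\lambda\to0$ we therefore have
\[
m\lambda\,r\to\frac1w,\qquad m\lambda\,R\to\frac1{E(w)},
\]
locally uniformly where $wE(w)\ne0$. Since $E(0)\ne0$, all zeros of $E(w)-\overline w$ lie in this region. So $1/E(w)-1/\overline w$ has $3d-2$ non-singular zeros. They give $3d-2$ non-singular zeros of $R-\overline r$ with modulus comparable to $1/\lambda$.

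We have found $2mn+3d-2$ distinct zeros, and by Theorem~\ref{thm:genus} there are no others. $\Box$

\section{Proof of Theorem \ref{thm:poly}}\label{sec:poly}

Put $\nu=\gcd(n,m)$.

\begin{proposition}\label{prop:polyupper}
$W(n,m)\le(m+2)n-m-\nu$.
\end{proposition}

\noindent\textit{Proof.}
The case $m=1$ is~\cite{ks}, so let $m\ge2$. By Theorem~\ref{thm:main}, $p-\overline q$ has finitely many zeros. By Lemma~\ref{lem:pm} and Sard's theorem we may assume they are non-singular, so that small perturbations do not decrease their number. Near $\infty$ use the coordinate $\tau=p^{1/n}$, and write
\[
q=b_m\tau^m+b_{m-1}\tau^{m-1}+\cdots .
\]
After adding a small multiple of $z^{m-1}$ to $q$, we have $b_{m-1}\ne0$.

Let $\omega\neq1$ range over the $n$-th roots of unity. Put $j=j(\omega)=m$ if $\omega^m\ne1$, and $j=m-1$ otherwise. Regarding $q$ as a function of $\tau$, we have
\begin{equation}\label{eq:diff}
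q(\omega\tau)-q(\tau)=b_j(\omega^j-1)\tau^j\big(1+O(1/\tau)\big).
\end{equation}
So $(p,q)$ is injective near $\infty$, and hence reduced. By Lemma~\ref{lem:dense} we may assume it is regular. Let $N$ be the number of zeros. Proposition~\ref{prop:double} gives a transverse immersion of $\C$ with $(n^2-N)/2$ positive double points. We now close it up to a sphere.

Let $Q(\tau)=b_m\tau^m+b_{m-1}\tau^{m-1}+\gamma\tau$, where $\gamma=0$ if $m=2$ and $\gamma$ is generic if $m>2$. Then $Q$ also satisfies \eqref{eq:diff}, and each polynomial $Q(\omega\tau)-Q(\tau)$ has $j(\omega)$ simple roots, one of which is $0$. In particular $Q'(0)\ne0$. Take $T$ large. Let $\chi$ be a smooth function of $|p|$ with values in $[0,1]$, equal to $0$ for $|p|\le T^n$ and to $1$ for $|p|\ge(2T)^n$. In the immersion $\Pi(p,\overline q)$, replace $q$ by
\[
\tilde q=(1-\chi)\,q+\chi\,Q(T^2/\overline\tau).
\]
This function is smooth on $\C_\infty$, and $\max|\tilde q|=O(T^m)$. By \eqref{eq:deg}, the resulting map $\tilde\Phi:\C_\infty\to\CP^2$ has degree $n$.

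On $|\tau|\ge T$ we have $|p|>\max|\tilde q|$, so $(p,\overline{\tilde q})$ stays off the diagonal. Thus $\tilde\Phi$ is an immersion there: at finite points because $p'\ne0$, and at $\infty$ because $Q'(0)\ne0$. The same inequality shows that a double point involving this region has the form $\{\tau,\omega\tau\}$ with $\tilde q(\omega\tau)=\tilde q(\tau)$.

There is no such double point with $T\le|\tau|\le2T$. Indeed, $T^2/\overline\tau$ is then large and is a positive multiple of $\tau$. By \eqref{eq:diff} for $q$ and for $Q$, the difference $\tilde q(\omega\tau)-\tilde q(\tau)$ is a convex combination of two non-zero numbers with nearly equal arguments.

On $|\tau|>2T$ the map $\tilde\Phi$ is holomorphic. An ordered pair $(\tau,\omega\tau)$ gives a double point exactly when $\xi=T^2/\overline\tau$ is a non-zero root of $Q(\omega\xi)-Q(\xi)$. Both sheets are graphs over the coordinate $p$ and the root is simple, so the sheets are transverse. The number of these ordered pairs is at most
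\[
\sum_\omega\big(j(\omega)-1\big)=(n-1)(m-1)-(\nu-1).
\]
Fact~\ref{fact:thom} now gives
\[
n^2-N+(n-1)(m-1)-(\nu-1)\ge(n-1)(n-2),
\]
which is the claim. $\Box$

\medskip
For the lower bounds we need a polynomial with one very degenerate fixed point and many attracting ones. We obtain it by quasiconformal surgery and pinching, both standard techniques (see~\cite{bf} and~\cite{tan}).

\begin{lemma}\label{lem:parabolic}
Let $1\le j\le k-1$. There is a polynomial $E$ of degree $k$ with
\[
E(0)=0,\qquad E'(0)=1,\qquad E^*(E(w))=w+O(w^{2j+1}),
\]
and with $k-1-j$ distinct points $w\neq0$ at which $E(w)=\overline w$ and $E'(w)=0$.
\end{lemma}

\noindent\textit{Proof.}
For $0\le\mu<1$ let
\[
\beta_\mu(z)=\frac{\overline z\,(\overline z-\mu)}{1-\mu\overline z}.
\]
This is a proper self-map of the unit disk of degree two, and $0$ attracts the whole disk. Its fixed points on the circle are $1$ and the two roots $z_\pm$ of $z^2+(1-\mu)z+1$. Let $I_\mu$ be the union of the radii $[0,z_\pm]$. As $\mu\to1$, we have $z_\pm\to\pm i$, and $\beta_\mu(z)\to-\overline z$ in $C^1$ on the closed left half of the disk. So the derivative of $\beta_\mu(z)-z$ along each of the two radii tends uniformly to $0$. Integrating from $z_\pm$, we get
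\begin{equation}\label{eq:slow}
|\beta_\mu(z)-z|\le\varepsilon_\mu(1-|z|)\quad\text{on }I_\mu,\qquad\text{where }\varepsilon_\mu\to0 .
\end{equation}

Take $G$ from Fact~\ref{fact:chain}. Each $U_i$ is a bounded Fatou component of the hyperbolic polynomial $G\circ G$, hence a Jordan domain, and on it $G$ is conformally conjugate to $\beta_0$. Also, some quasiconformal self-map of the disk conjugates $\beta_0$ to $\beta_\mu$ near the circle; one defines it on a fundamental annulus and lifts. Composing, we get a homeomorphism $\psi_i$ from the closure of $U_i$ to the closed disk, quasiconformal inside, that conjugates $G$ to $\beta_\mu$ near $\partial U_i$. Rotation by a cube root of unity commutes with $\beta_0$ and permutes its three fixed points on the circle cyclically. So we can arrange that $\psi_i\{x_{i-1},x_i\}=\{z_+,z_-\}$.

For $i\le j$, replace $G$ on $U_i$ by $\psi_i^{-1}\circ\beta_\mu\circ\psi_i$. This changes $G$ only on a compact subset of $U_i$. Pull back the standard conformal structure by $\psi_i$, spread it to the iterated preimages of these $U_i$ by $G$, and keep the standard structure elsewhere. The result is invariant and has bounded dilatation. By the measurable Riemann mapping theorem, the new map is conjugate to $G_\mu=\overline{E_\mu}$, where $E_\mu$ is a polynomial of degree $k$. After an affine conjugation, $E_\mu$ is monic and centered.

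All finite critical points of $G_\mu$ have bounded orbits. So the monic centered polynomial $G_\mu\circ G_\mu=E_\mu^*\circ E_\mu$ has a connected filled Julia set, which therefore lies in $|w|\le2$. This disk contains the critical points and critical values of $E_\mu$, so the coefficients of $E_\mu$ are bounded.

For $i\le j$, let $\phi_i$ be $\psi_i^{-1}$ followed by the conjugacy to $G_\mu$. It is holomorphic in the disk, continuous up to the circle, bounded by $2$, and satisfies $G_\mu\circ\phi_i=\phi_i\circ\beta_\mu$. The compact set $\Gamma_\mu=\bigcup_{i\le j}\phi_i(I_\mu)$ is connected. It contains $2j+1$ distinct fixed points of $G_\mu$, namely the $\phi_i(0)$ and the images of $x_0,\dots,x_j$. By \eqref{eq:slow} and the Schwarz--Pick lemma, $|G_\mu(w)-w|\le4\varepsilon_\mu$ on $\Gamma_\mu$.

Along some sequence $\mu\to1$, we have $E_\mu\to E$, and $\Gamma_\mu$ converges in the Hausdorff metric. Its limit is a connected set of fixed points of $\overline E$, hence a single point $w_0$. By Hurwitz's theorem, $E^*(E(w))-w$ vanishes at $w_0$ to order at least $2j+1$. In particular $|E'(w_0)|=1$. Conjugating $\overline E$ by a translation and a rotation, we make $w_0=0$ and $E'(0)=1$.

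The $k-1-j$ fixed critical points untouched by the surgery converge, along a subsequence, to fixed critical points of $\overline E$. These are simple roots of $E^*(E(w))-w$, so they are distinct from one another and from $0$. $\Box$

\medskip
The next construction uses two pencils of lines, as does Wilmshurst's example~\cite{wil}. Let $E$ be as in Lemma~\ref{lem:parabolic}, with $km\le n\le(2j+1)m$, and put $\ell=k-1-j$. We also allow, for any $n>m$, the choice $E(w)=w$ and $\ell=0$.

The function $\varphi(w)=(w+E(w))/2$ satisfies $\varphi(0)=0$, $\varphi'(0)=1$, and $\varphi^*(E(w))-\varphi(w)=\big(E^*(E(w))-w\big)/2$. Hence
\[
\varphi^*(E(z^m))-\varphi(z^m)=c_0z^n+O(z^{n+1}),
\]
where $c_0=0$ if $m\nmid n$ or if $E(w)=w$. Take a small $\epsilon\ne0$ such that $c=c_0+\epsilon$ is non-zero with generic argument. Take a generic $a\in\C$, and then a small $\eta>0$. Set
\[
q=z^m,\qquad p=E(z^m)+\epsilon z^n+c\big[(z-\eta a)^n-z^n\big].
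\]
Then $\deg p=n$. The $\ell$ fixed critical points give $m\ell$ sense-reversing zeros of $E(z^m)-\overline z^{\,m}$ away from the origin, and these persist for $p-\overline q$.

Near the origin, $p-\overline q$ differs by a smooth non-vanishing factor from
\[
H=\varphi^*(p)-\varphi^*(\overline q)=\big[\varphi^*(p)-\varphi(q)\big]+2i\im\varphi(q).
\]
Put $z=\eta s$ and let $\eta\to0$. The bracket divided by $\eta^n$ tends to $c(s-a)^n$, and $\varphi(q)/\eta^m$ tends to $s^m$. So, in $C^1$ on compact sets,
\[
\eta^{-n}\re H+i\eta^{-m}\im H\longrightarrow L(s)=\re\big(c(s-a)^n\big)+2i\im s^m .
\]
The zeros of $L$ are the crossings of $n$ lines through $a$ with $m$ lines through $0$. By the generic choices there are $mn$ of them, all non-singular. The sum of their signs is the winding number $\iota$ of $L$ on a large circle. Counting the crossings of the real axis by $L$, which occur at $\arg s=\pi l/m$, we find
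\begin{equation}\label{eq:iota}
\iota=\frac12\sum_{l=0}^{2m-1}\sgn\re\big(c\,e^{\pi il(n-m)/m}\big).
\end{equation}
Thus $p-\overline q$ has at least $(mn-\iota)/2+m\ell$ sense-reversing zeros. Add a small generic constant to $p$, so that all zeros are non-singular. Then \eqref{eq:arg} gives
\begin{equation}\label{eq:lower}
W(n,m)\ge mn+n+2m\ell-\iota .
\end{equation}
When $c_0=0$, replacing $\epsilon$ by $-\epsilon$ changes the sign of $\iota$, so we may assume $\iota\le0$. We apply \eqref{eq:lower} in three ways.

\begin{enumerate}
\item Take $E(w)=w$. Then $W(n,m)\ge mn+n+|\iota|$, which gives the lower bound of the theorem when $n<2m$. If $n-m$ divides $2n$, then $n-m$ is $\nu$ or $2\nu$. In the first case the upper bound is $mn+n$, so it is attained. In the second case the upper bound is $mn+n+\nu$. Here $m/\nu$ is odd and the terms of \eqref{eq:iota} have period $m/\nu$. So $\iota$ is an odd multiple of $\nu$, and the upper bound is again attained.

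\item Let $n=km$ with $k\ge2$, and take $j=\lfloor k/2\rfloor$. If $k$ is even, the terms of \eqref{eq:iota} alternate, so $\iota=0$, while $2\ell=k-2$. If $k$ is odd, then $\iota\le m$ and $2\ell=k-1$. Either way $W(n,m)\ge(m+2)n-2m$, which is the upper bound.

\item Let $km<n<(k+1)m$ with $k\ge2$, and take $j=\lceil k/2\rceil$. Then $\iota\le0$ and $2\ell\ge k-3$. So $W(n,m)\ge mn+n+m(k-3)>(m+2)n-4m$.
\end{enumerate}
Together with Proposition~\ref{prop:polyupper}, this proves Theorem~\ref{thm:poly}. $\Box$

\section{Final remarks}

When $\deg R=\deg r=n$, the solution set can be a curve, as noted in~\cite{kn}. If it is finite, the reduction in Section~\ref{sec:upper} still applies and gives $N\le\#Z=2n^2$. The construction of Section~\ref{sec:sharp}, with $D=1$ and a small $\eta$ of admissible argument, gives $2n^2$ non-singular zeros. So for equal degrees the B\'ezout bound is sharp.

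The coefficient of $g$ in Theorem~\ref{thm:genus} cannot be lowered. The examples in~\cite{lrz} are $z^dA(|z|^2)+B(|z|^2)$, where $A$ and $B$ have degree $m$ and $AB$ has simple non-zero roots. For large $d=n-m$ they have at least $(4m+1)d$ zeros. The corresponding curve $z^d=-B(x)/A(x)$ has genus $(d-1)(m-1)$, and Theorem~\ref{thm:genus} gives $(4m+1)d+2m(m-1)$. We do not claim that the theorem is sharp for every triple $(n,m,g)$.

Theorem~\ref{thm:poly} determines $W(n,m)$ up to an error smaller than $3m$, but not exactly for all pairs. It gives, for instance, $W(n,2)=4n-4$ for even $n$, and $W(n,n-2)=n^2-n+2-\gcd(n,2)$. The first case it leaves open is $W(5,2)$, which by the estimates above and \eqref{eq:arg} is $15$ or $17$.

\end{document}
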